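\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}\newcommand{\MM}{\mathbb M}\newcommand{\NN}{\mathbb N}
\newcommand{\VV}{\mathbb V}\newcommand{\Sy}{\mathbb S}\newcommand{\BB}{\mathbb B}
\newcommand{\hO}{\widehat{\mathcal O}}\newcommand{\cR}{\mathcal R}\newcommand{\cM}{\mathcal M}
\newcommand{\p}{\mathfrak p}\newcommand{\fl}{\mathfrak l}\newcommand{\fF}{\mathfrak F}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\HT}{\mathrm{HT}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\inn}{\mathrm{in}}\newcommand{\out}{\mathrm{out}}
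\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Explicit reciprocity at all primes]{Heegner classes on Shimura curves and explicit reciprocity at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Longo, Magrone and Walchek proved an explicit reciprocity law for quaternionic big Heegner points over $\Q$, for ordinary forms and a prime $p$ that splits in the imaginary quadratic field. We prove such a law, in its dual exponential form, with no hypothesis at $p$. The prime may be split, inert or ramified, the form may have any slope and local type, and the quaternion algebra may ramify at $p$. The base is any totally real field, and the residual representation is arbitrary. We deduce the Bloch--Kato conjecture in analytic rank zero, at every prime, for Hilbert modular forms of trivial central character twisted by anticyclotomic characters whose infinity type dominates the weight at exactly one real place.
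\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to free the explicit reciprocity law of Longo, Magrone and Walchek \cite{LMW} from all hypotheses at $p$, to extend it to totally real fields, and to apply it to Bloch--Kato Selmer groups.

The main theorem of \cite{LMW} carries a result of Castella \cite{Cas} over to Shimura curves over $\Q$. It is an equality, up to units,
\begin{equation}\label{old}
\mathscr L^{\mathrm{alg}}_{\mathbb I,\boldsymbol\xi}=\mathscr L^{\mathrm{an}}_{\mathbb I,\boldsymbol\xi}
\end{equation}
between the Perrin-Riou logarithm of the big Heegner point of a Hida family \cite{How,LV} and a $p$-adic $L$-function of Bertolini--Darmon--Prasanna type \cite{BDP}. It requires $p$ to be split and the forms to be ordinary, with further conditions on the level, the weight and the residual representation. At a form of weight $k$ and a character of infinity type $(j,-j)$ with $j\ge k/2$, the left side interpolates a dual exponential and the right side a toric period. These points are Zariski dense, so the content of \eqref{old} is the relation between those two numbers. That relation makes sense for every prime and every form, even when neither side of \eqref{old} is available, and it is the one we generalize.

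Let $F$ be a totally real field, $K/F$ a CM extension and $p$ any prime. Let $\pi$ be a cuspidal representation of $\mathrm{PGL}_2(\A_F)$ which is a discrete series of weight $2r_\sigma$ at each real place $\sigma$. Let $\chi$ be a Hecke character of $K$, trivial on $\A_F^\times$, of infinity type $(j_\sigma,-j_\sigma)_\sigma$. Our only assumption is that
\begin{equation}\label{range}
|j_\sigma|\ge r_\sigma\quad\text{for exactly one real place }\sigma=\tau.
\end{equation}
For $F=\Q$ this is the range just described. Let $V$ be the self-dual $p$-adic representation of $\pi$ and put $W=V|_{G_K}\otimes\chi$. Let $B\supset K$ be a quaternion algebra over $F$ to which $\pi$ transfers, split at $\tau$ and at no other real place.

We define a space $\cM$ of equivariant functionals on the completed homology of the Shimura curves of $B$. Applied to Heegner points, each $\Psi\in\cM$ gives a class $\kappa_\chi(\Psi)\in H^1(K,W)$. Let $S$ be the space of holomorphic forms in the transfer of $\pi$, of a fixed tame level, and let $P_\chi$ be the algebraic toric period on $S$. Let $D$ be the two-dimensional de Rham module of $V^*$ at $\tau$. Our main result (Theorem \ref{main}) attaches to $\Psi$ a linear map $\cR_\Psi\colon D\to S$, independent of $\chi$, such that
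\begin{equation}\label{new}
\exp^*_\theta\kappa_\chi(\Psi)=P_\chi\bigl(\cR_\Psi(\theta)\bigr)\qquad\text{for all }\theta\in D.
\end{equation}
If $\theta$ spans the Hodge line, $\cR_\Psi(\theta)$ is the form attached to $\Psi$ by Faltings's Eichler--Shimura isomorphism. Moreover, at a non-split prime every linear map $D\to S$ is of the form $\cR_\Psi$. At a split prime the same holds for every map whose values vanish in the Jacquet module.

We give two applications. First, the specializations of big Heegner points in the range \eqref{range} are among our classes. We thus obtain their reciprocity law in every even weight, whether $p$ is split, inert or ramified (Corollary \ref{hida}). Second, for every prime $p$, including $p=2$, we prove (Corollary \ref{selmer})
\begin{equation}\label{BK}
L(1/2,\pi_K\otimes\chi)\ne0\quad\Longrightarrow\quad H^1_f(K,W)=0.
\end{equation}

For $F=\Q$ and $p$ split, reciprocity laws for forms of finite slope are proved in \cite{CH,Cas,JLZ,Mag,LMW}, and cases of \eqref{BK} in \cite{CH,Mag,CD}. These laws are obtained by computing logarithms of cycles and then interpolating. The formulas of \cite{LZZ} over totally real fields, and of \cite{AI,FW} at non-split primes, concern such logarithms, outside the range \eqref{range}. Burungale and Sangiovanni Vincentelli \cite{BSV} allow any local type at a split prime, for a different Euler system and for characters whose weight is dominated by that of the form.

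We compute the dual exponential directly. The class $\kappa_\chi(\Psi)$ is the value at CM points of a class on the whole curve. Relative Sen theory turns the latter into one differential form near a fibre of the Hodge--Tate period map, and into another away from it, and we show that the two glue. Several ideas come from earlier work. The classes are defined in the spirit of \cite{How,JLZ,Dis}. The reduction to a two-dimensional Lie algebra is modelled on Colmez's proof \cite{Col} of Kato's reciprocity law, as is the method of \cite{BSV}. The construction of elements of $\cM$ from the fibres of the period map, and the role of the Bol operator, are inspired by Pan \cite{Pan1,Pan2} and Howe \cite{Howe}; see \cite{QS,LSW} for Shimura curves. The proof of \eqref{BK} uses Kolyvagin's method, as in \cite{Nek}.

The law \eqref{new} is proved one character at a time. We do not construct $p$-adic $L$-functions, and we do not address the non-vanishing of big Heegner points at characters of finite order.

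\section{Notation and assumptions}

Fix embeddings $\overline\Q\subset\C$ and $\overline\Q\subset\overline\Q_p\subset C=\C_p$. We view $K$ inside $\overline\Q$ by an embedding above $\tau$, again denoted $\tau$, and let $\p\mid p$ be the resulting prime of $F$. Put $r=r_\tau$ and $k=2r$, and let $\varepsilon$ be the cyclotomic character. A finite extension $E\subset\overline\Q_p$ of $\Q_p$ serves both as coefficient field and as base field for rigid spaces. We enlarge $E$ whenever convenient, also in existence statements. Unadorned tensor products are over $E$.

\subsection{Shimura curves}
Consider the $F$-groups $G=B^\times/F^\times\supset\T=K^\times/F^\times$, and put $G_p=G(F\otimes_\Q\Q_p)$. Let $\PP$ be the conic of Borel subgroups of $G$. Write $\A_f$ for the finite ad\`eles of $F$. For $U=U^pU_p$, with $U^p$ fixed and neat and $U_p\subset G_p$ variable, let $Y_U/F$ be the Shimura curve with
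\[Y_U(\C)=G(F)\backslash(\PP(\C)-\PP(\mathbb R))\times G(\A_f)/U.\]
Let $X_U$ be its compactification; $X_U=Y_U$ unless $B=\mathrm M_2(\Q)$. Write $Y_\infty$ and $X_\infty$ for the limits over $U_p$. We let $G(\A_f)$ act on the left, by $g[y,a]=[y,ag^{-1}]$. The set of geometric components is $F_+^\times\backslash\A_f^\times/(\A_f^\times)^2\mathrm{Nrd}(U)$. It is independent of $U_p$ for $U_p$ small, and $G(\A_f^p)$ acts transitively on it.

Call a prime $\fl\nmid p$ \emph{good} if it is unramified in $K$ and $U^p$ has a hyperspecial factor at $\fl$ containing the maximal compact subgroup of $\T(F_\fl)$. We write $\ell$ for the norm of $\fl$. Fix a good prime $\fl_0$ acting trivially on the components, and put $\Theta=T_{\fl_0}-\ell_0-1$. This operator kills locally constant functions on $X_{\infty,C}$.

\subsection{Modular forms}
Let $\Sy$ be the tensor product, over $\sigma\neq\tau$, of the irreducible representations of $G\times_{F,\sigma}E$ of dimension $2r_\sigma-1$. The associated flat automorphic bundle $\mathcal S$ has trivial Hodge filtration. Both are trivial if $F=\Q$. Put
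\[\Omega^m=\Omega^1_{X_U}(\log\text{cusps})^{\otimes m}\otimes_{\mathcal O}\mathcal S.\]
The conic $\PP$ gives a flat conic bundle $\PP_\dR$ with a Hodge section. A \emph{projective coordinate} $q$ on the curve is the restriction to this section of a horizontal fibre coordinate $\mathbf q$. The Bol operator $\partial^{k-1}\colon\Omega^{1-r}\to\Omega^r$ is given in such a coordinate by $\Phi(dq)^{1-r}\mapsto\Phi^{(k-1)}(dq)^r$. This two-term complex is quasi-isomorphic to the logarithmic de Rham complex of weight $(2r_\sigma)$.

Let $\lambda$ be the system of eigenvalues of the good Hecke operators on $\pi$, and let $[\lambda]$ denote eigenspaces. Put $S=\varinjlim_{U_p}H^0(X_{U,E},\Omega^r)[\lambda]$. We use the following standard facts \cite{Car2,Sai}. The representation $V$ is absolutely irreducible with determinant $\varepsilon$, and arithmetic Frobenius at a good $\fl$ has characteristic polynomial $X^2-\lambda(T_\fl)X+\ell$. It is de Rham, with Hodge--Tate weights $r_\sigma,1-r_\sigma$ at $\sigma$. Its Weil--Deligne representations at all finite places are pure of weight $-1$. In particular $\pi$ is tempered and $\lambda(\Theta)\neq0$.

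The space $D=\Hom_{E[G_E]}(V,B_\dR)$ has a basis $\omega,\eta$, where $\omega$ has exact filtration degree $r$ and $\eta$ has exact filtration degree $1-r$.

\subsection{Toric periods}\label{periods}
The $p$-adic avatar of $\chi$ is a character of $\T(F)\backslash\T(\A_f)$ of the form
\[\chi(a)=\chi_0(a)\prod_\sigma\mu_\sigma(a_p)^{j_\sigma}.\]
Here $\chi_0$ is locally constant, and $\mu_\sigma$ is $a\mapsto a/\bar a$ followed by an embedding above $\sigma$. We choose $\mu_\tau$ so that $j=j_\tau\geq r$, and take $U$ so small that $\chi_0$ is trivial on $U\cap\T(\A_f)$.

Let $h,\bar h$ be the fixed points of $\T$ on $\PP$, and $w$ a coordinate with $w(h)=0$ and $w(\bar h)=\infty$. We name the points so that $w(ay)=\mu_\tau(a)w(y)$. Put $x=[h,1]$. Shimura's reciprocity law reads $\gamma x=\mathrm{rec}(\gamma)x$ for $\gamma\in G_K$, where $\mathrm{rec}\colon G_K\to\T(F)\backslash\T(\A_f)$ is the Artin map or its inverse. We view $\chi$ as a Galois character through $\mathrm{rec}$. Neither side of \eqref{BK} is affected by inverting $\chi$.

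By \eqref{range} there is a functional $e\neq0$ on $\Sy$, unique up to scalars, with $e\circ a^{-1}=\prod_{\sigma\ne\tau}\mu_\sigma(a)^{j_\sigma}e$. Let $e_\dR$ be an algebraic functional of the same weight on $\mathcal S_x$. Choose an algebraic coordinate $\mathbf q$ on $\PP_{\dR,x}$ with its zero at the Hodge point and its pole at the other $\T$-fixed point. Extend $\mathbf q$ and $\mathcal S_x$ horizontally, and expand $\phi\in S$ at $x$ as $\sum_i c_i(\phi)q^i(dq)^r$. Set $c_\chi=e_\dR\circ c_{j-r}$ and
\[P_\chi(\phi)=\int_{\T(F)\backslash\T(\A_f)}\chi_0(a)\,c_\chi(a^*\phi)\,da,\]
with total volume $1$. The integrand is locally constant.

Over $\C$ the coordinate $q$ is a multiple of $w$. So $i!\,c_i(\phi)$ is, up to a CM period, the value at $x$ of the $i$-th Maass--Shimura derivative of $\phi$. Thus $P_\chi$ is Waldspurger's toric period. The theorems of Waldspurger, Tunnell and Saito \cite[\S1.4]{YZZ} say that $L(1/2,\pi_K\otimes\chi)\ne0$ if and only if this period is non-zero for some $B$ and $U^p$. Condition \eqref{range} forces that $B$ to be split at $\tau$ and at no other real place.

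\section{Heegner classes}

\subsection{Completed cohomology}
Let $J_U$ be the Jacobian of $X_U$. Put $\widetilde H_1=\varprojlim_{U_p}T_pJ_U$ and $\widetilde H^1=\Hom_{\rm cts}(\widetilde H_1,E)$. The space
\[\Pi=(V\otimes\widetilde H^1[\lambda])^{G_F}\]
is an admissible unitary Banach representation of $G_p$ \cite{Em1}. Its elements are Galois equivariant maps $\widetilde H_1\to V$. By the congruence relation and Chebotarev's theorem, each element of $G_F$ satisfies on $\widetilde H^1[\lambda]$ its characteristic polynomial on $V^*$. The quotient of $E[G_F]$ by these relations is $\mathrm{End}(V^*)$ \cite{BLR}. Hence
\begin{equation}\label{typic}
\widetilde H^1[\lambda]=V^*\otimes\Pi.
\end{equation}

\subsection{Coefficient modules}
For $\rho\in p^\Q$, let $\MM_\rho$ be the space of $\Sy$-valued $r$-differentials on the circle $|w|=\rho$, modulo those holomorphic on the disc $|w|\ge\rho$ of $\PP$. Its elements are the series
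\[\sum_{i>-k}a_iw^i(dw)^r,\qquad a_i\in\Sy,\quad|a_i|\rho^i\to0.\]
Let $\LL_\rho$ be the subspace where $i\geq0$, and put $\VV=\MM_\rho/\LL_\rho$. A small $U_p$ acts on these spaces, and the maps $\MM_\rho\to\MM_{\rho'}$ for $\rho'<\rho$ are equivariant.

We pair $\MM_\rho$ with $(1-r)$-differentials on $|w|\geq\rho$ by the residue for which this disc is the interior, that is, by minus the coefficient of $dw/w$. This identifies $\VV$ with $\Hom(H^0(\PP,\Omega_\PP^{1-r}),\Sy)$, the algebraic representation of weight $(2r_\sigma)$. Let $\pr_\chi\colon\MM_\rho\to E$ be the pairing with $w^{r-j-1}(dw)^{1-r}$, followed by $e$. Then $\pr_\chi\circ u^{-1}=\chi(u)\pr_\chi$ for $u$ in the torus of $U_p$. Put
\[\cM=\varinjlim_{\rho,U_p}(\Pi\hot\MM_\rho)^{U_p},\qquad\overline\cM=\varinjlim_{U_p}(\Pi\otimes\VV)^{U_p},\]
and write $\Psi\mapsto\overline\Psi$ for the projection.

\subsection{Kummer classes}
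The maps $X_U\to J_U$, $y\mapsto\Theta y$, are compatible and equivariant. Compatible systems of $p$-power division points of $\Theta y$ form a $G_p$-equivariant $\widetilde H_1$-torsor $\Xi$ on $X_\infty$. An element $\Psi\in\cM$ is an equivariant map $\widetilde H_1\to V\otimes\MM_\rho$, so we obtain
\[\xi_\Psi=\lambda(\Theta)^{-1}\Psi_*\Xi\in H^1(Y_U,V\otimes\MM_\rho).\]
This is a $\lambda$-eigenclass, because $\Theta$ commutes with Hecke correspondences. By the Albanese property, its restriction to $X_{\infty,\overline\Q}$ is $\Psi$. The same construction applies to $\overline\cM$.

Let $H$ be the ring class field corresponding to $U\cap\T(\A_f)$. An element $\gamma\in G_H$ with $\mathrm{rec}(\gamma)=u\in U$ acts on the fibre of $\MM_\rho$ at $x$ by $u_p^{-1}$. We can therefore define
\[\kappa(x)=\pr_\chi(x^*\xi_\Psi)\in H^1(H,W),\qquad\kappa_\chi(\Psi)=[H:K]^{-1}\cor_{H/K}\kappa(x).\]
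Classes $\kappa(gx)$, for $g\in G(\A_f^p)$, are defined in the same way over the field of definition of $gx$. If $a\in\T(\A_f^p)$ runs through representatives of $\Gal(H/K)$, then
\begin{equation}\label{average}
\mathrm{res}_H\,\kappa_\chi(\Psi)=[H:K]^{-1}\sum_a\chi_0(a)\kappa(ax).
\end{equation}

\section{Sen theory on Shimura curves}

\subsection{Period coordinates}\label{coord}
By \cite[Theorem 1.2]{DLLZ}, the local system on $Y_{U,E}$ attached to an algebraic representation of $G_p$ is de Rham. It is associated with the corresponding filtered automorphic bundle $(\mathcal V,\nabla)$, compatibly with tensor products and Hecke translations. The Hodge--Tate filtration gives a $G_p$-equivariant map $\pi_\HT\colon Y_\infty\to\PP_E$, invariant under prime-to-$p$ translations. Put $z=w\circ\pi_\HT$. We use the pro-\'etale site and the period sheaves of \cite{Sch1}. We write $\BB^a=t^a\BB_\dR^+/t^{n_0}\BB_\dR^+$ with $n_0$ large, and $R^i$ for higher direct images to the \'etale site.

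Let $Z=\mathrm{Spa}\,A$ be \'etale over $Y_{U,E}$, with a toric coordinate $Q$. Put $dq=dQ/Q$, with dual derivation $\partial$. Let $Z_m=\mathrm{Spa}\,A_m$ be obtained by adjoining $\mu_{p^m}$ and $Q^{1/p^m}$, and let $\Gamma_m=\Gal(Z_\infty/Z_m)$. Sending $Q^{1/p^m}$ to $[Q^\flat]^{1/p^m}$ makes $\BB^+_\dR(Z_\infty)$ an $A_m$-algebra. We have $\gamma[Q^\flat]=\exp(b(\gamma)t)[Q^\flat]$ for the Kummer cocycle $b$. Setting $Q=[Q^\flat]$ in the comparison isomorphism identifies the local system, tensored with $\BB_\dR^+$, with $\mathrm{Fil}^0(\mathcal V\otimes_A\BB_\dR)$ over $Z_\infty$. Here $\gamma$ acts on $\mathcal V$ by $\exp(b(\gamma)t\nabla_\partial)$.

By the Kodaira--Spencer isomorphism, $\PP_\dR$ has locally a fibre coordinate $y$, vanishing on the Hodge section, such that $\nabla_\partial y=-1-uy^2$ with $u\in A$. Take $\mathcal V$ to be the bundle of vertical vector fields. The lattice $\mathrm{Fil}^0$ then has basis $t\partial_y$, $y\partial_y$, $t^{-1}y^2\partial_y$. Therefore
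\[s=y/t\]
is a coordinate on $\PP$ over $\BB_\dR^+$. Modulo $t$, the point $s=\infty$ is $\pi_\HT$, and a change of chart changes $s$ by an affine map of slope $dq'/dq$. Let $\nabla_0,\nabla_1$ be the basis of $\mathfrak b=\mathrm{Lie}\,\Gamma_m$ dual to $\log\varepsilon$ and $b$. Then $[\nabla_0,\nabla_1]=\nabla_1$, and
\begin{equation}\label{nabla}
\nabla_0=t\partial_t-s\partial_s,\qquad\nabla_1=t\partial-(1+ut^2s^2)\partial_s.
\end{equation}
Vector fields in $s$ act on differentials by Lie derivative, and $\partial$ acts on $\mathcal S$ by the connection.

Near a classical point we may take $Q=\exp q$ with $q$ a projective coordinate, put $y=\mathbf q-q$, and trivialize $\mathcal S$ horizontally. We call this a \emph{flat chart}. In a flat chart $u=0$, and $\mathbf q=q+ts$ is Galois invariant.

\subsection{Dual exponentials}\label{CM}
The comparison isomorphism at $x$ commutes with $\T(F)$. For the choices of \S\ref{periods} it therefore reads $\mathbf q=\Omega_pw$ and $e=\Omega'e_\dR$, with $\Omega'\in(B_\dR^+)^\times$. At the point $Q^\flat=1$ of the flat chart we get
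\begin{equation}\label{atx}
ts=\mathbf q=\Omega_pw.
\end{equation}
So $\Omega_p\in t(B_\dR^+)^\times$ and $z(x)=\infty$. Likewise $z([\bar h,1])=0$. By prime-to-$p$ translation, $z$ takes both values on every geometric component.

Put $\Omega_\chi=\Omega_p^j\Omega'$; it is a period of $\chi$. By Tate's theorem, $H^1(E,\BB^a\otimes\chi)$ is the line spanned by $\Omega_\chi\log\varepsilon$ if $a\le j<n_0$, and is zero if $a>j$. For $\kappa\in H^1(K,W)$ and $\theta\in D$, define $\exp^*_\theta\kappa\in E$ by
\[\theta(\kappa|_{G_E})=\exp^*_\theta\kappa\cdot\Omega_\chi\log\varepsilon.\]
By \cite[Ch.~II, Theorem 1.4.1]{Kat}, this is the $\tau$-component of the Bloch--Kato dual exponential, paired with $\theta$. That component takes values in a two-dimensional space. The component at the conjugate embedding $\bar\tau$ is zero, since $\mathrm{Fil}^0D_\dR(W)$ vanishes there.

\subsection{Decompletion}
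Fix radii $\rho_0<\rho_1<\rho$, and let $U_p$ preserve all circles $|w|=\rho'$ with $\rho_0\le\rho'\le\rho$. Write $s=g(w)$, with $g$ a M\"obius transformation over $\BB^+_\dR(Z_\infty\times_{Y_U}Y_\infty)$. Finite level functions are dense modulo $t$. After replacing $Z$ by an \'etale cover of some $Z_m$, we can thus find $g_0\in\mathrm{PGL}_2(A)$ such that $w'=g_0^{-1}(s)$ is so close to $w$, modulo $t$, that it defines the same circles and discs. Near a classical point we may take $g_0$ constant.

Let $\NN$ be $\LL_{\rho'}$, $\MM_{\rho'}$ or $\VV$. The sections of $\NN\hot\BB^a$ over $Z_\infty$ are convergent series in the $w'^i(dw')^r$. Let $\mathsf N_m$ be the space of those with coefficients in $t^a\mathcal S(Z_m)[t]$. It is stable under $\Gamma_m$ for large $m$, and $\mathfrak b$ acts on it by \eqref{nabla}.

\begin{lemma}\label{decomp}
For $i\le1$ we have $\varinjlim_mH^i(Z_m,\NN\hot\BB^a)=\varinjlim_mH^i(\mathfrak b,\mathsf N_m)$. The same holds for the graded pieces $\NN\hot\hO(a)$.
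\end{lemma}

\begin{proof}
Since $Z_\infty$ is affinoid perfectoid, the left side is the continuous cohomology of $\Gamma_m$ in the sections over $Z_\infty$. We first show that for large $m$ these may be replaced by $\mathsf N_m$. It suffices to treat a graded piece. There the sections are the direct sum of three subspaces: $\mathsf N_m$; its completed tensor product with the kernel of Tate's normalized trace onto $E(\mu_{p^m})$; and the closed span of the terms involving $Q^c$ with $p^mc\notin\Z$.

Let $\gamma_1$ and $\gamma_0$ generate the geometric and cyclotomic parts of $\Gamma_m$. For trivial coefficients, $\gamma_1-1$ is invertible on the third summand and $\gamma_0-1$ on the second, with inverses bounded independently of $m$. The action of $\Gamma_m$ on our basis tends to the identity in operator norm, so these operators remain invertible. For the same reason $\gamma_0-1$ is invertible on both terms of the complex computing the $\gamma_1$-cohomology of the second summand. Hence the last two summands have no cohomology.

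A class in $H^1$ is an extension of the trivial module by the Banach module $\mathsf N_m$. A group action on such an extension is norm-continuous, hence analytic near $1$. Conversely, an action of $\mathfrak b$ by bounded operators exponentiates near $1$. This gives the comparison in the limit.
\end{proof}

A cocycle of $\mathfrak b$ is a pair $(f_0,f_1)$ with $\nabla_0f_1-\nabla_1f_0=f_1$. The class $\log\varepsilon\cup f$ is represented by $(f,0)$. We have $H^0=(\ker\nabla_1)^{\nabla_0=0}$ and an exact sequence
\begin{equation}\label{HS}
0\to\ker\nabla_1/\nabla_0\ker\nabla_1\to H^1\to(\operatorname{coker}\nabla_1)^{\nabla_0=1}\to0.
\end{equation}

\subsection{Graded pieces}
On the graded pieces $\nabla_1=-\partial_s$. Let $\epsilon_i$, for $1\le i\le k-1$, be the functional ``coefficient of $s^{i-1}(ds)^{1-r}$'' on $H^0(\PP,\Omega_\PP^{1-r})$. With $\epsilon_k=0$ we have
\[\nabla_1\epsilon_i=i\epsilon_{i+1},\qquad\nabla_0(t^a\epsilon_i)=(a+i-r)t^a\epsilon_i.\]
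The map $\bar\delta\colon\Omega^{1-r}\to\VV\otimes\hO(1-r)$, $\Phi(dq)^{1-r}\mapsto\Phi t^{1-r}\epsilon_{k-1}$, is independent of the chart.

Cover $Y_{U,E}$ by $Y^\inn=\{|z|\le\rho_1\}$ and $Y^\out=\{|z|\ge\rho_1\}$. On $Y^\inn$ let $R^i_\inn$ be the direct limit of $R^i$ as $\rho'$ decreases to $\rho_1$. On $Y^\out$ let $R^i_\out$ be the limit as $\rho'$ decreases to $\rho_0$. The modules have the following shape in the coordinate $s$.

On $Y^\inn$, the region $|w|\ge\rho'$ is a disc in the affine $s$-line, with centre $s_0=g_0(\infty)$. Then $\MM$ consists of series in $(s-s_0)^{-i}(ds)^r$ with $i\ge1$, and $\LL$ of those with $i\ge k$. If $(\nabla_0-s_0\nabla_1)f=f$, we write $[f]$ for the class of the cocycle $(s_0f,f)$. We use this notation on graded pieces, and on $\BB^a$ when $s_0$ is constant.

On $Y^\out$, the region $|w|\le\rho'$ is a disc in the affine $s$-line, with centre $s_1=g_0(0)$. Then $\MM$ consists of series in $(s-s_1)^i(ds)^r$ with $i>-k$, and $\LL$ of those with $i\ge0$. The terms with $i<0$ are the classes of differentials on $|w|\ge\rho'$ whose only singularity is a pole of order less than $k$ at $\pi_\HT$. They form a canonical complement to $\LL\hot\hO$. Let $\reg\colon\MM\hot\hO\to\LL\hot\hO$ be the projection, and $\delta$ the lift of $\bar\delta$ to the complement.

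\begin{lemma}\label{graded}
\begin{enumerate}
\item The sheaf $R^1(\VV\otimes\hO(a))$ is $\log\varepsilon\cup\bar\delta(\Omega^{1-r})$ for $a=1-r$, is canonically $\Omega^r$ for $a=r$, and is zero otherwise.
\item We have $R^0_\inn(\MM\hot\hO(a))=0$ for all $a$, $R^1_\inn(\LL\hot\hO(a))=0$ for $a\ne1-r$, and $R^1_\inn(\MM\hot\hO(a))=0$ for $a\neq r$. For $a=r$ the last sheaf maps isomorphically onto the $\Omega^r$ of (1), and $[\phi\,t^r(s-s_0)^{-1}(ds)^r]\mapsto\phi(dq)^r$.
\item For $i\le1$ and $a\ne r$ we have $R^i_\out(\LL\hot\hO(a))=0$. The map $\phi(dq)^r\mapsto-\log\varepsilon\cup\phi\,t^r(ds)^r$ is an isomorphism $\Omega^r\simeq R^1_\out(\LL\hot\hO(r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{decomp} and \eqref{HS}. On $\VV$, the kernel of $\nabla_1$ is spanned by $\epsilon_{k-1}$ and its cokernel by $\epsilon_1$. We send $\phi\,t^r\epsilon_1$ in the cokernel to $\phi(dq)^r$. This is independent of the chart, because the canonical isomorphism of $R^1\hO(1)$ with the sheaf of $1$-forms sends the Kummer class of $Q$ to $dq$. This proves (1).

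Series can be integrated term by term after an arbitrarily small change of radius. So on $Y^\inn$ the operator $\nabla_1$ is injective, with cokernel spanned by the first term: $i=1$ for $\MM$ and $i=k$ for $\LL$. On that term $\nabla_0=a+i-r$, which gives (2). On $Y^\out$ the operator $\nabla_1$ is surjective on $\LL$, with kernel spanned by $(ds)^r$. There $\nabla_0=a-r$, which gives (3).
\end{proof}

\subsection{Eichler--Shimura maps}
The kernel and cokernel of $\nabla_1$ on $\VV$ give Faltings's Hodge--Tate sequence
\[0\to H^1(X_{U,C},\Omega^{1-r})(r-1)\xrightarrow{\ \bar\delta\ }H^1(Y_{U,\overline\Q},\VV)\otimes C\to H^0(X_{U,C},\Omega^r)(-r)\to0.\]
For compact curves it is the Leray sequence combined with the primitive comparison theorem \cite[Theorem 5.1]{Sch1}. For modular curves see \cite{Fal,RC}. By \cite[Corollary 2.2.18]{Em1} and \eqref{typic}, and since $\Theta$ kills completed $H^0$, we have $H^1(Y_{U,\overline\Q},\VV)[\lambda]=V^*\otimes(\Pi\otimes\VV)^{U_p}$. We obtain $G_p$-equivariant isomorphisms
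\begin{equation}\label{ES}
S\simeq\overline\cM\simeq\varinjlim H^1(X_{U,E},\Omega^{1-r})[\lambda],\qquad\phi_\Psi\leftrightarrow\overline\Psi\leftrightarrow\beta_\Psi.
\end{equation}
Here $\phi_\Psi$ is the image of $\omega(\xi_{\overline\Psi})$ in $R^1(\VV\otimes\hO(r))=\Omega^r$, and $\bar\delta(\beta_\Psi)$ is the leading term of $\eta\otimes\overline\Psi$.

For modular curves, $\pi_\HT$ and the identification of the graded pieces of the Hodge--Tate filtration with automorphic line bundles extend over the cusps \cite{Sch2,HJ}. So $\bar\delta$ and $\delta$ extend too. In all cases $\bar\delta$ embeds $H^0(X_U,\Omega^{1-r})$ in the $\VV\otimes C$-valued functions on $X_{\infty,C}$, which are locally constant. Hence
\begin{equation}\label{killed}
\Theta\cdot H^0(X_U,\Omega^{1-r})=0.
\end{equation}

\begin{lemma}\label{cusps}
A rigid analytic $\lambda$-eigensection of $\Omega^m$ on $Y_U$ is an algebraic section on $X_U$.
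\end{lemma}

\begin{proof}
By GAGA only the cusps are at issue. The Fourier coefficients $a_n$ at a cusp tend to $0$ as $n\to-\infty$. For a prime $\ell\equiv1$ modulo the level we have $\ell^{1-m}a_{n\ell}+\ell^ma_{n/\ell}=\lambda(T_\ell)a_n$, and $\lambda(T_\ell)$ is $p$-integral. So $|a_n|\le\max(|a_{n\ell^i}|,|a_{n\ell^{i+1}}|)$ for all $i\geq0$. Thus $a_n=0$ for $n<0$.
\end{proof}

\section{Reciprocity laws}

If $\p$ splits in $K$, let $N$ be the unipotent radical of the stabilizer of $h$ in $G(F_\p)$. For a smooth representation $M$ of $N$, let $M^\circ$ be the span of the vectors $nm-m$. This is an exact functor. If $\p$ does not split, put $M^\circ=M$.

\begin{theorem}\label{main}
There is a linear map $\cM\to\Hom(D,S)$, $\Psi\mapsto\cR_\Psi$, independent of $\chi$, with the following properties.
\begin{enumerate}
\item For all $\theta\in D$ we have $\exp^*_\theta\kappa_\chi(\Psi)=P_\chi(\cR_\Psi(\theta))$. The components of $\exp^*\kappa_\chi(\Psi)$ at the embeddings of $K$ other than $\tau$ vanish.
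\item $\cR_\Psi(\omega)=\phi_\Psi$.
\item Every linear map $D\to S^\circ$ is of the form $\cR_\Psi$.
\end{enumerate}
\end{theorem}

\subsection{The reciprocity law}\label{proof}
We prove (1) and (2). Put $c=\theta(\xi_\Psi)\in H^1(Y_{U,E},\MM_\rho\hot\BB^{1-r})$.

\emph{Step 1: two differentials.} The image of $c$ in $R^1(\VV\otimes\hO(1-r))$ is a $\lambda$-eigensection of $\Omega^{1-r}$. It vanishes by Lemma \ref{cusps} and \eqref{killed}. By Lemma \ref{graded}, $c$ therefore comes, locally on $Y^\inn$ and on $Y^\out$, from a class $c_1$ with coefficients in $\MM\hot\BB^r$. On $Y^\inn$ the class $c_1$ is unique, and its leading term is a section $\cR^\inn$ of $\Omega^r$ by Lemma \ref{graded}(2). On $Y^\out$ we apply $\reg$ to the leading term and obtain a section $\cR^\out$ of $\Omega^r$ by Lemma \ref{graded}(3).

It suffices to check at classical points that $\cR^\out$ is independent of $c_1$. In a flat chart the point $s=\infty$ is invariant to all orders in $t$, so $\reg$ is defined on $\MM\hot\BB^{1-r}$. By Lemma \ref{graded}(3),
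\[R^1_\out(\LL\hot\BB^{1-r})\simeq R^1_\out(\LL\hot\BB^r)\hookrightarrow\Omega^r,\]
and $\cR^\out$ is the image of $\reg c$. This proves independence. Now write $\cR^\out=f(q)(dq)^r$. The section $f(\mathbf q)(d\mathbf q)^r=f(q+ts)t^r(ds)^r$ is Galois invariant. The injectivity above then gives
\begin{equation}\label{key}
\reg c=-\log\varepsilon\cup f(\mathbf q)(d\mathbf q)^r.
\end{equation}

\emph{Step 2: gluing.} On $Y^\inn\cap Y^\out$ write $\cR^\inn=\phi(dq)^r$. The leading term of $c_1$ is represented by $(s_0f_1,f_1)$, where $f_1=\phi\,t^r(s-s_0)^{-1}(ds)^r$. To compute its image at the smaller radius, subtract from $f_1$ a combination of the $(s-s_1)^i(ds)^r$, $-k<i<0$, which cancels its pole at $s=\infty$. This correction is zero in $\MM$ at the larger radius, and is killed by $\reg$ at the smaller one. So $\reg f_1$ is the restriction of $f_1$ to the small disc.

That disc does not contain $s_0$, so the series
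\[f_2=\phi\,t^r\log\Bigl(\frac{s-s_0}{s_1-s_0}\Bigr)(ds)^r\]
converges on it. We have $\nabla_1f_2=-f_1$ and $\nabla_0f_2=-\phi\,t^r(ds)^r-s_0f_1$. Adding the coboundary of $f_2$ turns $(s_0f_1,f_1)$ into $(-\phi\,t^r(ds)^r,0)$. Hence $\cR^\out=\cR^\inn$ on the intersection.

The two sections glue to a section $\cR_\Psi(\theta)$ on $Y_U$. The construction is additive and commutes with prime-to-$p$ translations, so this is a $\lambda$-eigensection. By Lemma \ref{cusps} it lies in $S$. Both $Y^\inn$ and $Y^\out$ meet every component, so either restriction determines it. Since $\cR^\out$ is compatible with decreasing $\rho_0$, the form does not depend on the radii. If $\theta=\omega$ we may take $c_1=c$, and then $\cR^\inn=\phi_\Psi$ by definition. This proves (2).

\emph{Step 3: CM points.} The point $x$ lies in $Y^\out$. By \eqref{atx}, the kernel of $\reg$ at $x$ is spanned by the $w^i(dw)^r$ with $i<0$, so $\pr_\chi=\pr_\chi\circ\reg$. Pulling \eqref{key} back to $x$ gives
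\[x^*\reg c=-\log\varepsilon\cup\sum_{i\ge0}c_i(\cR_\Psi(\theta))\,\Omega_p^{i+r}w^i(dw)^r.\]
Recall that $\pr_\chi$ is $-e$ applied to the coefficient of $w^{j-r}(dw)^r$. Therefore
\[\theta(\kappa(x))=c_\chi(\cR_\Psi(\theta))\,\Omega_\chi\log\varepsilon.\]
The same formula holds at $ax$, for $a\in\T(\A_f^p)$, with $a^*\cR_\Psi(\theta)$ in place of $\cR_\Psi(\theta)$. Now \eqref{average} gives the formula in (1).

\emph{Step 4: the other embeddings.} The embedding $\bar\tau$ was treated in \S\ref{CM}. Let $\sigma\ne\tau$ be an embedding of $F$; the curves are now compact. By the conjugation theorem for Shimura curves \cite[\S3.1]{YZZ}, the base change of the tower along $\sigma$ is the tower for the quaternion algebra split at $\sigma$ with the same finite ramification. So \S\ref{coord} applies to it.

Write $\MM_\rho=\VV_\sigma\otimes\MM'$, where $\VV_\sigma$ is the factor of $\Sy$ at $\sigma$. The group $U_p$ acts on $\MM'$ through the other embeddings, whose Hodge filtrations are now trivial. For these, $y$ itself is a coordinate over $\BB^+_\dR$. Thus Lemma \ref{decomp} holds, and $\mathfrak b$ acts trivially on $\MM'$ modulo $t$. The proof of Lemma \ref{graded}(1) then shows that, for $a<r_\sigma$, the sheaf $R^1(\MM_\rho\hot\hO(a))$ vanishes unless $a=1-r_\sigma$. In that case it is $\log\varepsilon\cup R^0$. Its global sections are locally constant functions on the geometric tower, so they contain no non-zero $\lambda$-eigenvector.

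For $\theta$ in the de Rham module of $V^*$ at $\sigma$, the class $\theta(\xi_\Psi)$ therefore comes locally from $\BB^{r_\sigma}$. Since $|j_\sigma|<r_\sigma$, Tate's theorem gives $H^1(E,\BB^{r_\sigma}\otimes\chi)=0$ at both embeddings above $\sigma$. So the dual exponential of $\kappa(gx)$ vanishes at every embedding that does not extend $\tau\colon K\to E$, for all $g\in G(\A_f^p)$. This completes the proof of (1).\qed

\subsection{Construction of classes}
We turn to (3). For $\NN=\LL$ or $\MM$, consider the group of $U_p\times G_E$-equivariant torsors under $\NN_\rho\hot\hO(1-r)$ on $X_{\infty,C}$. In the compact case this is $H^1(Y_{U,E},\NN_\rho\hot\hO(1-r))$, and in general it maps to that group. Let $\mathbf H^1(\NN)$ be the direct limit over $\rho$, $U_p$ and $E$.

\begin{lemma}\label{descent}
Every element of $\mathbf H^1(\NN)[\lambda]$ is the leading term of $\eta(\xi_\Psi)$ for some $\Psi\in(\Pi\hot\NN_\rho)^{U_p}$.
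\end{lemma}

\begin{proof}
Apply the primitive comparison theorem to the proper curves $X_U$ modulo $p^n$, and pass to the limit over $U_p$ and $n$. This gives
\[H^1(X_{\infty,C},\NN_\rho\hot\hO(1-r))=\widetilde H^1\hot\NN_\rho\hot C(1-r).\]
Forgetting the equivariance sends our class to an invariant $\lambda$-eigenvector of this space. The Galois invariants of $V^*\otimes C(1-r)$ are spanned by $\eta$. By \eqref{typic} the eigenvector is thus $\eta\otimes\Psi$ with $\Psi\in(\Pi\hot\NN_\rho)^{U_p}$. The leading term of $\eta(\xi_\Psi)$ has the same image. The kernel of the forgetful map is group cohomology with values in $H^0(X_{\infty,C},\NN_\rho\hot\hO(1-r))$, so it is killed by $\Theta$. As $\lambda(\Theta)\ne0$, the two classes agree.
\end{proof}

Let $\fF=\{z=0\}\subset|X_{\infty,C}|$, and let $\jmath$ be the inclusion of its open complement. On $|X_{\infty,C}|$ take the direct limit, over $U_p$ and $E$, of the inverse images of the Bol complexes. Let $H^i_\dR$, $H^i_\dR(\fF)$ and $H^i_c$ be the hypercohomology of this complex, of its restriction to $\fF$, and of its image under $\jmath_!\jmath^{-1}$. The first is the direct limit of the de Rham cohomology groups at finite level. The exact sequence
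\begin{equation}\label{excision}
H^0_\dR(\fF)\to H^1_c\to H^1_\dR\to H^1_\dR(\fF)
\end{equation}
carries the Hecke operators and a smooth action of the stabilizer of $h$.

\begin{lemma}\label{lift}
Every element of $H^1_\dR[\lambda]^\circ$ lifts to $H^1_c[\lambda]$.
\end{lemma}

\begin{proof}
We use the standard description of the fibres of $\pi_\HT$; compare \cite[\S5]{Pan2}. The references below treat the curves attached to $B^\times$, or PEL curves with the same connected components. Our curves are quotients of the former by finite groups, and we take invariants.

Suppose that $\p$ splits in $K$, so that $B_\p$ is split and $h\in\PP(F_\p)$. At level $\p^m$, the image of $\fF$ is the closure of the part of the ordinary locus where the connected subgroup is the line $h$. That part is the tube of a union of smooth ordinary Igusa curves, on which $N(\mathcal O_\p)$ acts trivially (\cite[\S13.7]{KM}, \cite[\S9]{Car1}). Our flat bundle comes from an $F$-isocrystal on the smooth model of level prime to $\p$ \cite{Sai}. So $H^i_\dR(\fF)$ is the direct limit of the rigid cohomology groups of these Igusa curves. At the cusps logarithmic and rigid cohomology agree, because the residues are nilpotent. By functoriality $N(\mathcal O_\p)$ acts trivially on $H^i_\dR(\fF)$. So does $N$, which is the union of its conjugates under the torus. Hence \eqref{excision} gives a Hecke equivariant isomorphism $(H^1_c)^\circ\simeq(H^1_\dR)^\circ$.

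Suppose that $\p$ does not split, so that $h\notin\PP(F_\p)$. Let $\check B$ be obtained from $B$ by changing the invariants at $\p$ and $\tau$, and put $\check G=\check B^\times/F^\times$. If $B_\p$ is split, $\fF$ lies in the supersingular locus, which is uniformized by the Lubin--Tate tower \cite[\S11]{Car1}. If $B_\p$ is ramified, the whole curve is uniformized by the Drinfeld tower \cite{BZ}. By the duality of the two towers \cite[\S7]{SW}, in both cases
\[\fF=\check G(F)\backslash\check G(\A_f)/U^p.\]
This is a profinite set of $C$-points, on which $\T(F_\p)$ acts by translation through an embedding $K_\p\to\check B_\p$. At such a point the Bol operator is surjective on germs, so $H^1_\dR(\fF)=0$.

On the uniformizing space the flat bundle is constant, and $\check G(F)$ acts on it by the algebraic representation of weight $(2r_\sigma)$. So $H^0_\dR(\fF)$ embeds in the space of automorphic forms on $\check G$ of that weight. It is therefore a semisimple Hecke module, whose $\lambda$-part lies in the Jacquet--Langlands transfer of $\pi$ to $\check B$. By the dichotomy of Tunnell and Saito \cite[Theorem 1.3]{YZZ}, no character of $\T(F_\p)$ occurs both in $H^0_\dR(\fF)[\lambda]$ and in $H^1_\dR[\lambda]$.

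The Hecke action on $H^1_c$ is locally finite. Indeed, a class comes from a finite level and is supported in some $|z|\ge\rho$. The Hecke translates of it that vanish in $H^1_\dR$ come from horizontal sections on a fixed quasi-compact open $|z|\le\rho'$, and these form a finite-dimensional space. Since $\T(F_\p)$ is compact, it suffices to lift an eigenvector of $\T(F_\p)$. Take any lift, and project it to the same character and to the generalized $\lambda$-eigenspace. Its image under each $T_\fl-\lambda(T_\fl)$ comes from the corresponding part of $H^0_\dR(\fF)$, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\phi\in S^\circ$.

\emph{Step 1: prescribing the value at $\omega$.} Let $\beta$ correspond to $\phi$ under \eqref{ES}. Lift $\beta$ to $H^1_\dR[\lambda]^\circ$, then to $H^1_c[\lambda]$, and project to $\tilde\beta\in H^1(\jmath_!\Omega^{1-r})[\lambda]$. The map $\delta$ is defined on $|z|\ge\rho_1$, with values in $\MM_{\rho'}$ for $\rho'<\rho_1$. In the limit it induces a Hecke equivariant map $H^1(\jmath_!\Omega^{1-r})\to\mathbf H^1(\MM)$. Apply Lemma \ref{descent} to $\delta(\tilde\beta)$. Since $\delta$ lifts $\bar\delta$, we get $\Psi\in\cM$ with $\beta_\Psi=\beta$. Hence $\cR_\Psi(\omega)=\phi$.

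If $\p$ splits, choose a compact open $N_0\subset N$ over which $\phi$ has average zero, and subtract from $\Psi$ its average over $N_0$. The group $N_0$ preserves all small circles around $h$, so it commutes with $\cR$. We may thus assume that $\cR_\Psi(\eta)\in S^\circ$.

\emph{Step 2: prescribing the value at $\eta$.} A lift of $\phi\in H^1_\dR$ to $H^1_c$ is the same as a primitive of $\phi$ near $\fF$, modulo global sections of $\Omega^{1-r}$. By Lemma \ref{lift} and \eqref{killed}, applying $\Theta/\lambda(\Theta)$ and rescaling gives
\[\Phi\in H^0(\fF,\Omega^{1-r})[\lambda],\qquad\partial^{k-1}\Phi=-(k-2)!\,\phi.\]
The section $\Phi$ is defined on some $|z|\le\rho_2$ at finite level. Take $\rho<\rho_2$. On $|z|\le\rho_2$, the lifts of $\bar\delta(\Phi)$ to $\MM_\rho\hot\hO(1-r)$ form a torsor under $\LL_\rho\hot\hO(1-r)$. Glue it to the trivial torsor on $|z|\ge\rho_2$ by the section $\delta(\Phi)$. This construction is Hecke equivariant, so Lemma \ref{descent} gives $\Psi'\in(\Pi\hot\LL_\rho)^{U_p}$. As $\overline{\Psi'}=0$, we have $\cR_{\Psi'}(\omega)=0$.

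We compute $\cR_{\Psi'}(\eta)$ in a flat chart of $Y^\inn$, with $s_0$ constant. For $0\le i\le k-1$ put
\[f_i=t^{1-r+i}\,\Phi^{(i)}(q+ts_0)\,(s-s_0)^{i-k}(ds)^r.\]
By \eqref{nabla}, the operator $\nabla_0-s_0\nabla_1$ fixes $f_i$ and kills $(s-s_0)f_i$. For $i\leq k-2$,
\begin{equation}\label{bol}
\nabla_1\bigl((s-s_0)f_i\bigr)=(k-1-i)f_i+f_{i+1}.
\end{equation}
The leading term of $(s-s_0)f_0$ lifts $\bar\delta(\Phi)$. So $\eta(\xi_{\Psi'})$ and $(k-1)[f_0]$, which are classes with values in $\LL\hot\BB^{1-r}$, have the same leading term. They are equal by Lemma \ref{graded}(2). After mapping to $\MM$, relation \eqref{bol} gives
\[(k-1)[f_0]=-\frac1{(k-2)!}[f_{k-1}],\]
because $k$ is even. Hence $\cR^\inn=-\partial^{k-1}\Phi/(k-2)!=\phi$, and so $\cR_{\Psi'}(\eta)=\phi$.

The maps constructed in the two steps span $\Hom(D,S^\circ)$.
\end{proof}

\subsection{Arithmetic applications}

\begin{corollary}\label{selmer}
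Let $\pi$ and $\chi$ satisfy \eqref{range}. If $L(1/2,\pi_K\otimes\chi)\neq0$, then $H^1_f(K,W)=0$ for every prime $p$.
\end{corollary}

\begin{proof}
Choose $B$ and $U^p$ with $P_\chi\ne0$, as in \S\ref{periods}. If $\p$ splits, the local factor of $P_\chi$ at $\p$ is a zeta integral in the Kirillov model for $N$. It converges by temperedness, and it is non-zero on the compactly supported functions, which form $\pi_\p^\circ$. So in all cases $P_\chi\ne0$ on $S^\circ$. By Theorem \ref{main}, $\exp^*\kappa_\chi(\Psi)$ runs through the whole $\tau$-component of $D_\dR(W)$.

Put $W'=V\otimes\chi^{-1}=W^*(1)$, and let $\mathsf c\in G_F$ be complex conjugation. The operation $f^{\mathsf c}(g)=\mathsf cf(\mathsf cg\mathsf c)$ on cocycles exchanges the Selmer groups of $W$ and $W'$. Let $\varsigma\in H^1_f(K,W')$; we show that $\varsigma=0$. By purity, $H^1(K_v,W')=0$ for $v\nmid p$, and the localization of $\varsigma$ at $p$ is $\exp(d)$ for some $d\in D_\dR(W')$. Global reciprocity against all the $\kappa_\chi(\Psi)$ shows that the $\tau$-component of $d$ is zero.

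The representation $W$ is absolutely irreducible or a sum of two distinct characters. We can therefore fix $\Psi$ such that $\kappa=\cor_{H/K}\kappa(x)$ satisfies
\begin{equation}\label{generic}
\exp^*(\alpha\kappa)\ne0\qquad\text{for all non-zero }\alpha\in\mathrm{End}_{G_K}(W).
\end{equation}
The map $\lambda(\Theta)^{-1}\pr_\chi\Psi$ sends $\widetilde H_1$ into a $G_F$-stable lattice $\Lambda\subset V$. All the $\kappa(gx)$ are thus classes with values in $\Lambda(\chi)$. Let $\langle\ ,\ \rangle$ be a perfect alternating pairing on $\Lambda$.

\emph{Step 1: scaling.} Multiply $\varsigma$ by a power of $p$ so that it has values in $\Lambda(\chi^{-1})$ and is locally trivial at the bad primes away from $p$. We may also arrange the following. For each place $v\mid p$ of $H$ and each unramified \'etale algebra $L/H_v$, the class $\varsigma$ is the corestriction of an integral class over $L$ whose rational image is $\exp(bd)$, with $b\in\mathcal O_L$ of trace $1$.

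To see this, note that the elements $bd$ form a bounded set. By the open mapping theorem, applied to a filtration step of the Bloch--Kato fundamental exact sequence, they have bounded lifts. The cocycles $\exp(bd)$ therefore take values in a single lattice. A further fixed power of $p$ kills the torsion of $H^1(H_v,\Lambda(\chi^{-1}))$.

\emph{Step 2: a Kolyvagin class.} Let $\fl$ be a good prime, inert in $K$, whose Frobenius $\Fr$ acts as $\mathsf c$ on $\Lambda/p^n$. Put $a_\fl=\lambda(T_\fl)$ and $\varphi=\Fr^2$; then $p^n$ divides $a_\fl$ and $\ell+1$. Let $x'$ be a translate of $x$ at $\fl$ occurring in $T_\fl x$. The prime $\fl\mathcal O_K$ splits completely in the field of definition of $x\in Y_\infty$. The field of definition $H'$ of $x'\in Y_U$ is cyclic of degree $\ell+1$ over $H$, totally ramified at $\fl$ and unramified elsewhere. The trace and congruence relations for CM points \cite[\S4]{Nek} hold at every level, and the Jacobians have good reduction at $\fl$. So $\kappa(x)$ and $\kappa(x')$ are unramified at $\fl$, and
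\[\cor_{H'/H}\kappa(x')=a_\fl\kappa(x),\qquad\kappa(x')(\varphi)\equiv\Fr\,\kappa(x)(\varphi)\pmod{(\varphi-1)\Lambda}.\]

Let $\gamma$ be an inertia element generating $\Delta=\Gal(H'/H)$, and choose $\varphi$ trivial on $H'$. By Shapiro's lemma, represent $\kappa(x')$ by a cocycle $y\colon G_H\to\Lambda(\chi)[\Delta]$ whose augmentation is exactly $a_\fl\kappa(x)$. Modulo $(p^n,(\gamma-1)^2)$ we have $y=(\gamma-1)y'$, for a cocycle $y'$ with values in $\Lambda(\chi)/p^n$.

Locally at $\fl$, $y$ is the unramified cocycle $\varphi\mapsto\Fr\,\kappa(x)(\varphi)\otimes\sum_{i=0}^{\ell}\gamma^i$ plus the coboundary of some element. Let $m\in\Lambda$ be the augmentation of that element. Then $y'(\gamma)=m$ modulo $p^n$, and
\[(\varphi-1)m=\bigl(a_\fl-(\ell+1)\Fr\bigr)\kappa(x)(\varphi)=-\ell\,\Fr^{-1}(\varphi-1)\kappa(x)(\varphi).\]
Since $\varphi-1$ is injective on $\Lambda$, we get $y'(\gamma)=\Fr\,\kappa(x)(\varphi)$ modulo $p^n$. The same holds for the conjugates of $(x,x')$. So $\kappa'=\cor_{H/K}y'$ satisfies $\kappa'(\gamma)=\Fr\,\kappa(\varphi)$.

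At $v\mid p$, the class $\kappa(x')$ and its conjugates pair to zero with the class $\exp(bd)$ over $H'\otimes_HH_v$. This follows from Step 4 of \S\ref{proof}, since $d$ has no $\tau$-component. Reducing the $\mathcal O_E[\Delta]$-valued local pairing modulo $(p^n,(\gamma-1)^2)$ shows that $y'$ pairs to zero with $\varsigma$ at $v$. At the good primes other than $\fl$ both classes are unramified. Global reciprocity for $\kappa'$ and $\varsigma$ therefore gives
\begin{equation}\label{koly}
\langle\Fr\,\kappa(\varphi),\varsigma(\varphi)\rangle\equiv0\pmod{p^n}.
\end{equation}

\emph{Step 3: conclusion.} Let $\mathcal N\subset G_K$ be the kernel of $V\oplus\chi$. The Lie algebra of $G_K/\mathcal N$ is reductive, and it acts semisimply and, by purity, without invariants on $W$. Hence $H^1(G_K/\mathcal N,W)=0$, and $H^1(K,W)$ injects into $\Hom(\mathcal N,W)$. For $g\in\mathcal N$, let $\Fr$ approximate $\mathsf cg$ and let $n\to\infty$ in \eqref{koly}. We find
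\[\langle\mathsf c\kappa(g)+\kappa^{\mathsf c}(g),\ \varsigma(g)+\mathsf c\varsigma^{\mathsf c}(g)\rangle=0.\]
By polarization, this quadratic relation holds on the $E$-span of the image of $(\kappa,\varsigma^{\mathsf c},\kappa^{\mathsf c},\varsigma)|_{\mathcal N}$. That span is a subrepresentation of $W^2\oplus W'^2$. Their Hodge--Tate weights at $\tau$ show that $W$ and $W'$ have no common constituent. So the span is the sum of its two projections. Its projection $M\subset W^2$ therefore satisfies $\langle m_1,m_2\rangle=0$ for all $(m_1,m_2)\in M$.

We claim that $M\supset W\oplus0$. Otherwise, by semisimplicity, there are $\alpha_1\neq0$ and $\alpha_2$ in $\mathrm{End}_{G_K}(W)$ with $\alpha_1\kappa+\alpha_2\varsigma^{\mathsf c}=0$ on $\mathcal N$, and hence in $H^1(K,W)$. Applying $\exp^*$ contradicts \eqref{generic}. Thus the values of $\varsigma^{\mathsf c}$ on $\mathcal N$ are orthogonal to all of $V$. They vanish, and so $\varsigma=0$.
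\end{proof}

\subsection{Specializations of big Heegner points}
We return to Hida families. Let $F=\Q$ and let $B$ be split at $p$, with no condition on the decomposition of $p$ in $K$. Choose a $\Q_p$-rational coordinate $\zeta$ on $\PP$ whose zero is not fixed by $\T$. Write $\mathbf n(b)$ for $\zeta\mapsto\zeta+b$ and $\mathbf d(a)$ for $\zeta\mapsto a\zeta$. Let $w_0$ and $w_1$ be the values of $w$ and $dw/d\zeta$ at $\zeta=0$.

Let $\nu$ be an arithmetic point of a Hida family, with self-dual twist $\pi$. We recall the construction of \cite{How,LV} in our notation; the critical twist is built into the adjoint tower. Hida's ordinary projection, followed by $\nu$, is a non-zero vector $v\in\Pi$. It is fixed by $\mathbf n(\Z_p)$, the group $\mathbf d(\Z_p^\times)$ acts on it by $a^{r-1}$ times a character of finite order, and $\sum_{b\bmod p}\mathbf n(b)\mathbf d(p)v=\alpha v$ for a unit $\alpha$.

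The big Heegner point is made from the points $\mathbf d(p)^{-m}x$. Let $\T_m\subset\T(\Q_p)$ be the stabilizer of the ball $p^m\Z_p$, let $H_m$ be the corresponding ring class field of fixed tame level, and put $v_m=\alpha^{-m}\mathbf d(p)^mv$. The specialization $\mathfrak Z(\nu,\chi)\in H^1(K,W)$ is the limit of the corestrictions from $H_m$ of the $\chi$-twists of $\lambda(\Theta)^{-1}v_m(x^*\Xi)$. These classes are defined modulo increasing powers of $p$.

By \cite[Theorem 4.4.6]{Em2}, $v$ determines a $G_p$-equivariant map $\iota$ from a continuous principal series to $\Pi$. Its source is the space of continuous sections on $\PP(\Q_p)$ of $\Omega_\PP^{1-r}$ twisted by a locally constant equivariant line bundle. For a translation invariant section $e_0$ of the latter bundle on $\Q_p$, we have $v_m=\iota(1_{p^m\Z_p}e_0(d\zeta)^{1-r})$. The map $f\mapsto\iota(1_{\Z_p}e_0f)$ on $H^0(\PP,\Omega_\PP^{1-r})$ is a non-zero element of $\overline\cM$. Let $\mathcal F_\nu\in S$ correspond to it under \eqref{ES}. This is the ordinary eigenform at $\nu$, normalized by $\omega$.

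\begin{corollary}\label{hida}
For every $\chi$ with $j\ge k/2$ and all sufficiently large $n$,
\[\exp^*_\omega\mathfrak Z(\nu,\chi)=w_0^{j+1-r}w_1^{r-1}\Bigl(\frac{p^{r-1}}{\alpha}\Bigr)^{n}[H_n:K]\,P_\chi\bigl(\mathbf d(p)^n\mathcal F_\nu\bigr).\]
\end{corollary}

\begin{proof}
Take $n$ so large that $\T_n$ acts simply transitively on $p^n\Z_p$ and fixes $1_{p^n\Z_p}e_0$, and that $\chi=\mu_\tau^j$ on $\T_n$. For small $\rho$, the map $f\mapsto\iota(1_{p^n\Z_p}e_0f)$ on $(1-r)$-differentials on $|w|\ge\rho$ is an element $\Psi\in\cM$. Since $\mathbf d(p)$ multiplies $(d\zeta)^{1-r}$ by $p^{r-1}$, we have $\phi_\Psi=(p^{r-1}/\alpha)^n\mathbf d(p)^n\mathcal F_\nu$.

By the projection formula, corestriction from $H_m$ to $H_n$ replaces $v_m$ by $\sum_{u\in\T_n/\T_m}\chi(u)^{-1}uv_m$. These sums converge to the image under $\iota$ of the $\chi$-eigensection on $p^n\Z_p$ that agrees with $e_0(d\zeta)^{1-r}$ at $0$. That section is $w_0^{j+1-r}w_1^{r-1}e_0\,w^{r-j-1}(dw)^{1-r}$. Therefore
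\[\mathfrak Z(\nu,\chi)=w_0^{j+1-r}w_1^{r-1}[H_n:K]\,\kappa_\chi(\Psi),\]
and parts (1) and (2) of Theorem \ref{main} give the formula.
\end{proof}

If $p$ splits one may take $w=1+\zeta$. The right side is then a sum over CM points of conductor $p^n$, of the kind by which the analytic $p$-adic $L$-function is evaluated in \cite[\S3]{CH} and \cite[\S6.1]{LMW}. In that case Corollary \ref{hida} is the dual exponential form of \eqref{old}, in our normalization.

\end{document}
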